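\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate}
\usepackage[algoruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Otilde}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\ev}{ev}
\newcommand{\runin}[1]{\medskip\noindent\textbf{#1}}

\title{Fully Dynamic Near-Exact Distance Oracles:\\
Bypassing Dijkstra's Algorithm at Every Polynomial Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

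\begin{document}
\maketitle

\begin{abstract}
Much is known about oracles that report distances with stretch $1+\eps$ in a graph that is fixed or loses only a few edges. Far less is known when edges are inserted and deleted indefinitely. The available data structures are faster than a fresh run of Dijkstra's algorithm only in fairly dense graphs. In sparser graphs, one has to accept a larger stretch or spend at least linear time per operation.

We show that any polynomial average degree is enough to beat linear time. For every $\gamma>0$ there is a $\delta>0$ such that, for every constant $\eps>0$, weighted undirected graphs with $n$ vertices and $m\ge n^{1+\gamma}$ edges have a deterministic fully dynamic distance oracle with stretch $1+\eps$ whose amortized update time and query time are $O(m^{1-\delta})$. Under the $k$-cycle hypothesis, this statement fails for $\gamma=0$. In addition, we maintain all distances up to any fixed bound exactly, in truly sublinear time, in unweighted directed graphs of arbitrary density.
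\end{abstract}

\section{Introduction}
\label{sec:intro}

A distance oracle is a data structure that estimates the distance between two vertices of a graph faster than a shortest-path computation would. It has \emph{stretch} $\alpha$ if its answer to every query $(s,t)$ lies between $d(s,t)$ and $\alpha\cdot d(s,t)$. The oracles of Thorup and Zwick~\cite{TZ05} are small and fast, but their stretch is at least $3$ once the space is subquadratic. Bil\`o, Chechik, Choudhary, Cohen, Friedrich, and Schirneck~\cite{BCCCFS23} showed that a polynomial query time buys much more accuracy. Their oracle has stretch $1+\eps$, up to a small additive term, and subquadratic size in all undirected graphs. They later extended it to tolerate a small number of edge failures~\cite{BCCCFS24}.

We ask whether near-exact answers can still be given quickly when the graph keeps changing. A \emph{fully dynamic} oracle supports an unbounded sequence of edge insertions, edge deletions, and queries. There is a trivial solution: record the updates and answer each query with Dijkstra's algorithm in time $\Otilde(m)$. The first question about the problem is whether both kinds of operation can be made polynomially faster than that.

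For large constant stretch the answer is yes. Haeupler, Long, and Saranurak~\cite{HLS24} achieve update time $n^{\rho}$ with stretch $2^{\mathrm{poly}(1/\rho)}$. For stretch $1+\eps$, the known solutions rest on dynamic matrix inversion. They take time $O(n^{1.407})$ for a pair of vertices in an unweighted graph~\cite{BFN22} and about $n^{1.82}$ in a weighted graph~\cite{BN19}. These exponents drop with faster matrix multiplication, but the underlying bound for matrix inversion~\cite{BNS19} is $n^{5/4}$ even if $\omega=2$. To our knowledge, no previous oracle improves polynomially on the trivial solution for graphs with, say, $n^{1.1}$ edges, with or without weights.

Our main result removes this density threshold. Edge weights are polynomially bounded positive integers.

\begin{restatable}{theorem}{mainthm}
\label{thm:main}
For every $0<\gamma<1$, there is a $\delta=\Omega(\gamma^8)$ such that the following holds for every constant $\eps>0$. Weighted undirected graphs with $n$ vertices and at most $m$ edges have a deterministic fully dynamic distance oracle with stretch $1+\eps$, amortized update time $O(m^{1-\delta}+n^{1+\gamma})$, and query time $O(n^{1+\gamma})$. The oracle takes space $O(n^{2+\gamma})$ and is preprocessed in time $O(nm^{1-\delta}+n^{2+\gamma})$.
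\end{restatable}

There is no additive stretch, and the exponents do not depend on $\eps$. Applying the theorem with $\gamma/2$ gives the following.

\begin{corollary}
\label{cor:main}
For every $\gamma>0$, there is a $\delta>0$ such that, for every constant $\eps>0$ and all $m\ge n^{1+\gamma}$, there is a deterministic fully dynamic distance oracle with stretch $1+\eps$, preprocessing time $O(m^{2-\delta})$, and amortized update time and query time $O(m^{1-\delta})$.
\end{corollary}

The density assumption cannot be dropped from Corollary~\ref{cor:main} under the $k$-cycle hypothesis. It asserts that for every $\delta>0$ there is a $k$ for which directed $k$-cycles cannot be detected in time $O(m^{2-\delta})$; see~\cite{PVW20}. Indeed, the standard reduction uses color coding to unroll the input into $k+1$ layers, the last being a copy of the first. Forget the directions and subdivide every edge, so that $m=O(n)$. A vertex lies on a properly colored $k$-cycle if and only if its two copies have distance $2k$, and otherwise their distance is at least $2k+2$. So $O(m)$ queries with $\eps<1/k$ decide the instance.

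This leaves room for a saving in the sparsest graphs that depends on the accuracy. We obtain one for bounded distances, which are the ones occurring in the reduction.

\begin{restatable}{theorem}{shortthm}
\label{thm:short}
For every positive integer $h$, there is a $\delta>0$ such that unweighted directed graphs with at most $m$ vertices and at most $m$ edges have a deterministic fully dynamic oracle that reports $d(s,t)$ if it is at most $h$, and otherwise reports that it is larger. The amortized update time and the query time are $O(m^{1-\delta})$. The preprocessing time is $O(m^{2-\delta})$.
\end{restatable}

Both oracles rely on a new algorithm that multiplies a sparse matrix by many vectors. Its time per vector is polynomially smaller than the number of nonzero entries, even if each row has only a tiny polynomial number of them.

\begin{restatable}{theorem}{productthm}
\label{thm:product}
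Let $g$ be a sufficiently large integer constant and $D=\lceil N^{3/g}\rceil$. Given an $N\times N$ matrix $A$ and an $N\times D$ matrix $X$, both with entries in $\{0,1\}$, where $A$ is given as a list of at most $M$ ones, the integer product $AX$ can be computed deterministically in time
\[
\Otilde\Big(D\cdot\big(M N^{-1/g^8}+N^{1+11/g}\big)\Big).
\]
\end{restatable}

Our results have clear limits. We do not obtain stretch $1+\eps$ for all distances when $m=n^{1+o(1)}$. Unlike the static oracle of~\cite{BCCCFS23}, the oracle of Theorem~\ref{thm:main} does not have subquadratic space. The savings in the exponent are very small and the hidden constants are very large.

\paragraph{Related Work.}
The algebraic approach to dynamic graphs began with the path counting of King and Sagert~\cite{KS02} and the lazy low-rank updates of Demetrescu and Italiano~\cite{DI00}. It was developed further by Sankowski~\cite{San04} and by van den Brand, Nanongkai, and Saranurak~\cite{BNS19}. Our Lemma~\ref{lem:count} follows this scheme, with Theorem~\ref{thm:product} in place of dense matrix multiplication. Bergamaschi et al.~\cite{BHPVW21} and van den Brand, Forster, and Nazari~\cite{BFN22} combined algebraic data structures with near-additive spanners and emulators in unweighted graphs. For recent work on exact distances see~\cite{BKP26}. Karczmarz and Sankowski~\cite{KS23} obtain sublinear query time in sparse digraphs, with superlinear update time.

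Some algebra appears to be necessary. By a reduction of Abboud and Vassilevska Williams~\cite{AV14}, the bounds of Theorem~\ref{thm:main} for dense graphs already give a subcubic algorithm for Boolean matrix multiplication. Lower bounds from online matrix-vector multiplication~\cite{HKNS15} concern update times below $\sqrt m$ and do not apply to ours.

Theorem~\ref{thm:product} is inspired by the work of Alman and Vassilevska Williams~\cite{AV26} on selected entries of thin matrix products. From them we take the idea of splitting a tensor power of a small identity into a part that is cheap for each entry and a part that is shared among all entries. They start from an identity of Sch\"onhage~\cite{Sch81}, and the shared part costs slightly less than $N^2$. Follow-up work~\cite{Beyond26} solves reachability from a set $S$ of sources in time $O((m+n|S|)^{4/3-\xi})$ for a small $\xi>0$. We need a shared part of almost linear size and construct a different identity. Its ingredients are classical: decoding Reed--Muller codes along lines~\cite{BF90}, aggregating products whose cross terms involve fewer variables~\cite{Pan80}, and interpolating on the middle layers of the cube, as in work on matrix rigidity~\cite{AW17} and on the minrank of Kneser graphs~\cite{Hav18}.

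We also need a hopset that changes little with each update. Hopsets of stretch $1+\eps$ are known in the decremental setting~\cite{LN22}, and~\cite{HLS24} maintains related emulators of large constant stretch. The static part of our construction is the Thorup--Zwick hierarchy, derandomized as in~\cite{RTZ05} and analyzed as by Huang and Pettie~\cite{HP19} and Elkin and Neiman~\cite{EN19}. Rebuilding levels on the recently updated vertices is a common technique; see, e.g.,~\cite{FGNS23}. Lemma~\ref{lem:few} is in the spirit of the path decompositions of Chechik, Cohen, Fiat, and Kaplan~\cite{CCFK17}.

\section{Overview}
\label{sec:overview}

Consider first an acyclic graph of small depth with $N$ nodes and $M$ arcs, and the matrix that counts the paths between all pairs of nodes. An update changes this matrix by the product of one column and one row. If we store these two vectors, any entry can be evaluated in about $N$ steps, even after $N$ updates. The difficulty is that computing the column and the row takes a search of the whole graph. We therefore collect $D$ updates and perform their searches together. This helps only if $D$ searches cost less than $D$ times one search, which is what Theorem~\ref{thm:product} provides.

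In the product $AX$, each nonzero entry $(a,b)$ of $A$ moves $D$ numbers from row $b$ to row $a$. We write this linear map as a sum of two maps. The first has rank far below $D$ and is applied separately for each entry. The second comes from a space of dimension barely above $N$, so all entries can add up their coefficients before it is applied once. To find the decomposition, we view $a$ and $b$ as points over a finite field and encode the input and the output by low-degree polynomials. The move from $b$ to $a$ can then be replaced by a few moves from a point determined by $a+\zeta b$ to the point $a+\xi b$, where we are free to choose the vectors of slopes $\xi$ and $\zeta$. We use different slopes for the different columns of $X$. Combining moves saves work but creates cross terms. We arrange that in every cross term the two vectors of slopes nearly agree. Such a term depends on little more than one point, and there are only about $N$ points.

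To obtain small depth, we add a hopset to the input graph. Each change of the hopset is an update of the algebraic data structure, so we can afford only very few. As in~\cite{BCCCFS23}, we use lists of nearest vertices and a hitting set for those lists. We cut the resulting shortest-path trees into \emph{links} so that each edge lies on few links. A deletion destroys the links through the deleted edge, and we declare their endpoints to be \emph{terminals}. Any pair of vertices that has lost its short route is then close to the terminals, so the damage can be repaired by a number of new links that is nearly linear in the number of terminals. A repair still has to scan the graph. Fortunately it can be postponed, since a hopset with few unrepaired terminals keeps its stretch and only needs more hops.

\section{Preliminaries}
\label{sec:prelims}

Except in Theorem~\ref{thm:short}, the input $G=(V,E)$ is a simple undirected graph on a fixed set of $n$ vertices. It has at most $m$ edges at all times, where $n\le m\le n^2$, and weights in $\{1,\dots,W\}$ for some $W=n^{O(1)}$. We write $d(x,y)$ for the distance in the current graph. The \emph{hops} of a walk are its edges, and its \emph{length} is their total weight.

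We use the word RAM with words of logarithmic size. An amortized update time of $U$ means that the first $\tau$ updates take time $O(\tau U)$ beyond the stated preprocessing time. The parameters $\eps,\gamma,g,\kappa$ are constants, and we may assume that $\eps\le1$ is rational. Hidden constants may depend on these parameters, and $\Otilde$ also hides polylogarithmic factors.

We use two standard tools. The first is Yates's algorithm~\cite{Yat37}. If $Q_1,\dots,Q_k$ are matrices of constant size and $Q_r$ has at most $w_r$ rows and at most $w_r$ columns, then applying one factor at a time multiplies $Q_1\otimes\dots\otimes Q_k$ by a vector in $O(k\prod_r w_r)$ operations.

The second is source detection~\cite{RTZ05}. Given $B\subseteq V$ and an integer $q$, let the \emph{list} of a vertex $v$ consist of the $q$ vertices of $B$ nearest to $v$, with ties broken by a fixed order. If $v$ reaches fewer than $q$ vertices of $B$, its list contains all of those. Otherwise the list is \emph{full}. If $b$ is in the list of $v$, then it is in the list of every vertex on a shortest $b$-$v$-path. Hence the vertices whose list contains $b$ are spanned by a shortest-path tree rooted at $b$. All lists and trees can be computed deterministically in time $\Otilde(qm)$.

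\section{Searching from Many Sources at Once}
\label{sec:product}

This section proves the algebraic result. We first construct an identity of constant size and then take its tensor power.

\productthm*

\runin{Parameters.}
Let $\ell=g^5$ and let $p$ be any prime with $(2g\ell)^g\le p\le 2(2g\ell)^g$. Put $\F=\F_p$, $P=p^\ell$, and
\[
\cA=\Big\{0,1,\dots,\Big\lfloor\frac{p-2}{g\ell}\Big\rfloor\Big\}^{g\ell}\subseteq\F^{g\ell},
\qquad \cI=(\F^*)^\ell\times(\F^*)^\ell .
\]
Let $n_0=|\cA|$, $d_0=|\cI|$, and $w=2p^2d_0$. The grid $\cA$ has at least $p/(2g\ell)\ge p^{1-1/g}$ values in each coordinate, and $\log p=O(g\log g)$. For large $g$, we therefore have
\begin{equation}
\label{eq:params}
P^{g-1}\le n_0\le P^g\le 2^{g^8},\qquad d_0\le P^2,\qquad 4w\le P^3,\qquad w\exp(-g^2/2)\le d_0/6 .
\end{equation}
We divide the coordinates of $\F^{g\ell}$ into $\ell$ groups of size $g$. For $\xi\in\F^\ell$ and $b\in\F^{g\ell}$, the point $\xi b$ is obtained by multiplying the $r$-th group of $b$ by $\xi_r$, for every $r$. Inverses of vectors in $(\F^*)^\ell$ are taken entrywise.

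\runin{The local identity.}
We write $e_i$ for unit vectors. For $a,b\in\cA$, let $E_{ab}=e_ae_b^\top\otimes I_{d_0}$. This matrix copies row $b$ of an $n_0\times d_0$ array to row $a$. A \emph{dictionary} is a set of vectors in $\mathbb Z^{\cA\times\cI}$. A matrix has \emph{width} $x$ over a dictionary if it can be written as $UQV^\top$, where $Q$ is an integer matrix with at most $x$ rows and at most $x$ columns, and all columns of $U$ and $V$ belong to the dictionary.

\begin{lemma}
\label{lem:identity}
There are dictionaries $\cD$ and $\cD'$ with $|\cD|\le n_0P^3$ and $|\cD'|\le n_0P^{g+3}$, and a family $\cF$ of at most $n_0P^4$ matrices of width $w$ over $\cD$, such that for all $a,b\in\cA$ there are integer matrices with
\[
E_{ab}=S_{ab}+C_{ab}+p\,R_{ab}
\]
and the following properties.
\begin{enumerate}
\item[(i)] $E_{ab}$ and $S_{ab}$ have width $w$ over $\cD$.
\item[(ii)] $S_{ab}$ is a sum of at most $d_0/6$ members of $\cF$.
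\item[(iii)] Over $\cD'$, the matrix $C_{ab}$ has width $w\exp(-g^3/2)$, and $R_{ab}$ has width $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\F$ until we define $S_{ab}$. Interpolation on the grid extends any $x\in\F^{\cA}$ to a polynomial $f_x$ whose individual degrees are at most $(p-2)/(g\ell)$. Its total degree is at most $p-2$. For $z\in\F^{g\ell}$, let $\ev(z)\in\F^\cA$ be the vector with $\ev(z)^\top x=f_x(z)$ for all $x$. Then $\ev(a)=e_a$ for $a\in\cA$. The values of a univariate polynomial of degree at most $p-2$ sum to zero over $\F$. Hence,
\begin{equation}
\label{eq:line}
e_a=-\sum_{\lambda\in\F^*}\ev(a+\lambda y)\qquad\text{for all }a\in\cA,\ y\in\F^{g\ell}.
\end{equation}

Fix $a,b\in\cA$. For $\lambda,\mu\in\F^*$, define matrices $U^{\lambda\mu}$ and $V^{\lambda\mu}$ whose columns, indexed by $(\xi,\zeta)\in\cI$, are
\[
u^{\lambda\mu}_{\xi\zeta}=\ev(a+\xi b)\otimes e_{(\xi/\lambda,\,\zeta/\mu)}
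\quad\text{and}\quad
v^{\lambda\mu}_{\xi\zeta}=\ev\big(\zeta^{-1}(a+\zeta b)\big)\otimes e_{(\xi/\lambda,\,\zeta/\mu)} .
\]
Substituting $\xi=\lambda\nu$ and $\zeta=\mu\nu'$ and applying~\eqref{eq:line} twice gives
\begin{equation}
\label{eq:split}
\sum_{\lambda,\mu}U^{\lambda\mu}(V^{\lambda\mu})^\top
=\sum_{(\nu,\nu')\in\cI}\Big(\sum_\lambda\ev(a+\lambda\nu b)\Big)
\Big(\sum_\mu\ev(b+\mu^{-1}\nu'^{-1}a)\Big)^{\!\top}
\otimes e_{(\nu,\nu')}e_{(\nu,\nu')}^\top
=E_{ab}.
\end{equation}

Next, we construct a matrix $\Theta\in\F^{\cI\times\cI}$, independent of $a$ and $b$, with two properties:
\begin{enumerate}
\item[(a)] $I-\Theta$ has rank at most $2\exp(-g^3/2)\,d_0$;
\item[(b)] if $\Theta[(\xi,\zeta),(\xi',\zeta')]\ne0$, then $\xi$ and $\zeta'$ differ in at most $\ell/g$ positions.
\end{enumerate}
Let $\tau_r$ be the permutation matrix that exchanges $\xi_r$ and $\zeta_r$. The space $\F^\cI$ is the tensor product of $\ell$ copies of $\F^{\F^*\times\F^*}$, and $\tau_r$ acts on the $r$-th copy. As $p$ is odd, the exchange has an eigenbasis on one copy with eigenvalues $\pm1$. Let $\pi$ be the fraction of basis vectors with eigenvalue $-1$. Put $\tau=\prod_r\tau_r$ and $Z=\sum_r(I-\tau_r)/2$. On a tensor product of basis vectors of which $j$ have eigenvalue $-1$, the matrix $\tau$ acts as $(-1)^j$ and $Z$ acts as $j$.

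At most $\ell/g+1$ integers $j$ satisfy $|j-\pi\ell|\le\ell/(2g)$, and they are distinct modulo $p$. Choose a polynomial $f$ over $\F$ of degree at most $\ell/g$ with $f(j)=(-1)^j$ for all of them, and set $\Theta=\tau f(Z)$. Then $I-\Theta$ annihilates the product basis vectors for those $j$. By Hoeffding's inequality, the fraction of the remaining ones is at most $2\exp(-\ell/(2g^2))$, which proves~(a). Since the $\tau_r$ are commuting involutions, $f(Z)$ is a linear combination of products of at most $\ell/g$ distinct $\tau_r$. Thus $\Theta$ is a linear combination of permutations that exchange $\xi_r$ and $\zeta_r$ in all but at most $\ell/g$ positions. This proves~(b).

From now on, we identify $\F$ with $\{0,\dots,p-1\}\subseteq\mathbb Z$. Let $\cD=\{\ev(z)\otimes e_i\mid z\in\F^{g\ell},\,i\in\cI\}$, which has at most $P^gd_0\le n_0P^3$ elements. Define over the integers
\[
S_{ab}=\sum_{\lambda,\mu}U^{\lambda\mu}\,\Theta\,(V^{\lambda\mu})^\top .
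\]
This matrix has width $p^2d_0$ over $\cD$. The matrix $E_{ab}$ has width $d_0$ because $\cD$ contains all unit vectors. This shows~(i).

The matrix $S_{ab}$ is the sum of the terms $\Theta[(\xi,\zeta),(\xi',\zeta')]\,u^{\lambda\mu}_{\xi\zeta}(v^{\lambda\mu}_{\xi'\zeta'})^\top$. Group the nonzero terms according to $\xi$ and the set $J$ of positions in which $\xi$ and $\zeta'$ differ. There are at most $(p-1)^\ell2^\ell\le d_0/6$ classes, and the sum of each class has width $w$ over $\cD$. Let $b_J$ consist of the groups of coordinates of $b$ indexed by $J$. Because
\[
a+\zeta'b=(a+\xi b)+(\zeta'-\xi)\,b ,
\]
the sum of a class is determined by the tuple $(\xi,\,J,\,a+\xi b,\,b_J)$. By~(b), $b_J$ has at most $\ell$ coordinates. Over all $a$ and $b$, there are at most $P\cdot2^\ell\cdot P^g\cdot P\le n_0P^4$ such tuples. We let $\cF$ consist of the corresponding sums, which gives~(ii).

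By~\eqref{eq:split} and~(a), $E_{ab}-S_{ab}$ has rank at most $w\exp(-g^3/2)$ modulo $p$. Lift a rank factorization to the integers and call its product $C_{ab}$. Then $R_{ab}=(E_{ab}-S_{ab}-C_{ab})/p$ is an integer matrix of rank at most $d_0+p^2d_0+w\exp(-g^3/2)\le w$. It has an integer rank factorization, obtained from a basis of the lattice generated by its columns. Let $\cD'$ contain the vectors of both factorizations for all $a$ and $b$. Then~(iii) holds and $|\cD'|\le4wn_0^2\le n_0P^{g+3}$.
\end{proof}

All objects in the lemma have constant size and can be built into the algorithm.

\runin{Taking a tensor power.}
Let $k=\lceil\log N/\log n_0\rceil$ and $\theta=\lceil k/g\rceil$. From~\eqref{eq:params}, we get
\begin{equation}
\label{eq:power}
n_0^k=O(N),\qquad P^k=O(N^{1/(g-1)}),\qquad P^{2g\theta}=O(P^{2k}),\qquad 2^k\ge N^{1/g^8}.
\end{equation}
We first compute the product modulo $p^\theta$ for a matrix $X$ with $d_0^k$ columns. Numbers modulo $p^\theta$ have $O(\log N)$ bits. After padding with zeros, the rows are indexed by $\cA^k$ and the columns of $X$ by $\cI^k$. Regard $X$ as a vector $x$ indexed by $(\cA\times\cI)^k$. Then $AX$ is the vector
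\[
\sum_{(a,b):\,A[a,b]=1}\big(E_{a_1b_1}\otimes\dots\otimes E_{a_kb_k}\big)\,x .
\]

Expand the factors from left to right by Lemma~\ref{lem:identity}. Stop expanding a term as soon as it has $\theta$ factors of type $C$ or $\theta$ factors of type $R$, and leave its remaining factors as type $E$. Each term is described by a \emph{word} of length $k$ over $\{E,S,C,R\}$. The same set of at most $3^k$ words occurs for every pair $(a,b)$. A word with $i$ letters $R$ has coefficient $p^i$, so the words with $\theta$ letters $R$ vanish modulo $p^\theta$. Of the other words, we call those with $\theta$ letters $C$ \emph{narrow} and the rest \emph{shared}. A shared word has no letter $E$. Every word has at most $2\theta$ letters from $\{C,R\}$.

We treat one word at a time and add the results with their coefficients. Assign the dictionary $\cD'$ to the positions with letter $C$ or $R$, and $\cD$ to the others. The tensor product of these dictionaries has at most $(n_0P^3)^kP^{2g\theta}=O(NP^{5k})$ vectors. With Yates's algorithm, we tabulate the inner products of $x$ with all of them in time $\Otilde(NP^{5k})$. The output is kept as a linear combination of the same vectors, with one coefficient for each. At the end, it is converted to standard coordinates within the same time bound.

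In this representation, a product $\bigotimes_rU_rQ_rV_r^\top$ of matrices of widths $w_1,\dots,w_k$ can be applied to $x$ in time $\Otilde(\prod_rw_r)$. We read the entries of $(\bigotimes_rV_r)^\top x$ from the table, multiply by $\bigotimes_rQ_r$ using Yates's algorithm, and add the result to the coefficients of the columns of $\bigotimes_rU_r$.

For a narrow word, we do so for each nonzero entry of $A$. By Lemma~\ref{lem:identity} and~\eqref{eq:params}, the product of the widths is at most
\[
w^k\exp(-g^3\theta/2)\le\big(w\exp(-g^2/2)\big)^k\le(d_0/6)^k .
\]

For a shared word, we expand every factor of type $S$ further into members of $\cF$. Each nonzero entry of $A$ yields at most $(d_0/6)^k$ tensor products. Such a product is named by a member of $\cF$ for every position with letter $S$ and by a pair in $\cA^2$ for every other position. There are at most $(n_0P^4)^kP^{2g\theta}=O(NP^{6k})$ names. We first count, over all entries of $A$, how often each name occurs. Then we apply each named product once, scaled by its count, in time $\Otilde(w^k)=\Otilde(P^{3k})$.

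In both cases, the word takes time $\Otilde(M(d_0/6)^k+NP^{9k})$. Since there are at most $3^k\le P^k$ words, \eqref{eq:power} bounds the total time by
\[
\Otilde\big(Md_0^k/2^k+NP^{10k}\big)=\Otilde\big(d_0^k\,MN^{-1/g^8}+N^{1+11/g}\big).
\]

\runin{From residues to integers.}
We have $d_0^k\le P^{2k}=O(N^{2/(g-1)})$, which is at most $D$ for large $N$. Splitting the $D$ columns into at most $2D/d_0^k$ groups thus gives $AX$ modulo $p^\theta$ within the time bound of Theorem~\ref{thm:product}. From $p^{g\ell k}\ge n_0^k\ge N$, we get $p^\theta\ge N^{1/g^7}$. By the prime number theorem, the interval from which $p$ was chosen contains at least $g^7+1$ primes if $g$ is large. We run the algorithm for that many primes, each with its own parameters. The moduli are coprime and their product exceeds $N$. As the entries of $AX$ lie between $0$ and $N$, the Chinese remainder theorem recovers them. This completes the proof of Theorem~\ref{thm:product}.

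\section{A Hierarchy of Hopsets}
\label{sec:hopset}

A \emph{link} is a path in $G$, which we also regard as an additional edge between its endpoints whose weight is the length of the path. A link is \emph{destroyed} when one of its edges is deleted. Adding a set $H$ of links to $G$ does not change any distance.

Given $H$, $\alpha\ge1$, and $h$, we say that two vertices $x,y$ of the same component are \emph{served} if $G\cup H$ has an $x$-$y$-walk with at most $h$ hops and length at most $\alpha\, d(x,y)$. If all such pairs are served, $H$ is an \emph{$(\alpha,h)$-hopset}.

\begin{theorem}
\label{thm:hopset}
Let $\kappa$ be a positive integer constant, $\rho=1/\kappa$, and $0<\eps\le1$. A deterministic fully dynamic algorithm maintains a $(1+\eps,\Otilde(n^{3\rho}))$-hopset with $\Otilde(n^{1+\rho})$ links. Amortized per update, it adds or removes $\Otilde(n^{4\rho})$ links and takes time $\Otilde(mn^{-\rho}+n^{4\rho})$. The preprocessing time is $\Otilde(mn^\rho)$.
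\end{theorem}

The proof uses a relaxed notion. For $T\subseteq V$, we call $H$ an \emph{$(\alpha,h)$-hopset up to $T$} if, whenever two vertices $x,y$ of the same component are not served, each of them has a walk in $G\cup H$ to some vertex of $T$ with at most $h$ hops and length at most $\alpha\,d(x,y)$. A hopset up to $\emptyset$ is a hopset. The empty set is a $(1,0)$-hopset up to $V$.

\runin{Damage and repair.}

\begin{lemma}
\label{lem:damage}
Let $H$ be an $(\alpha,h)$-hopset of $G$. Let $G'$ be the graph after a sequence of updates and $H'\subseteq H$ the links that were not destroyed. If $T$ contains the endpoints of all updated edges and of all links in $H\setminus H'$, then $H'$ is an $(\alpha,h)$-hopset of $G'$ up to $T$.
\end{lemma}

\begin{proof}
Suppose $x$ and $y$ have finite distance $d$ in $G'$ and are not served there. Take a shortest $x$-$y$-path in $G'$. Let $z$ be its first vertex in $T$, or $z=y$ if there is none. No edge of the subpath from $x$ to $z$ was updated, so $G\cup H$ has an $x$-$z$-walk with at most $h$ hops and length at most $\alpha d$. If this walk uses an updated edge or a destroyed link, then its part before the first such hop lies in $G'\cup H'$ and ends in $T$. Otherwise, the whole walk lies in $G'\cup H'$. Then $z\ne y$ since the pair is not served, and so $z\in T$. The argument for $y$ is symmetric.
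\end{proof}

\begin{lemma}
\label{lem:repair}
Given $G$ and $T\subseteq V$, one can compute deterministically in time $\Otilde(mn^\rho)$ a set $H_T$ of $\Otilde(|T|\,n^\rho)$ links such that every edge lies on $\Otilde(n^\rho)$ of them and the following holds for every constant $\eta>0$. If $H$ is an $(\alpha,h)$-hopset up to $T$ and $\alpha+\eta\le2$, then $H\cup H_T$ is an $(\alpha+\eta,\,O(h+\log^2n))$-hopset.
\end{lemma}

\begin{proof}
Let $q=\lceil2n^\rho(1+\ln n)\rceil$ and $B_0=T$. For $i=0,\dots,\kappa-1$, run source detection for $B_i$ and denote the list of $v$ by $K_i[v]$. Let $B_{i+1}\subseteq B_i$ be a greedy hitting set for the full lists, computed in time $\Otilde(qn)$. Its size is at most $(1+\ln n)|B_i|/q\le|B_i|/(2n^\rho)$. Therefore, $B_\kappa=\emptyset$.

Consider one of the shortest-path trees computed along the way. Mark its vertices in $T$, which include the root, and keep only the paths from the root to marked vertices. The marked vertices and the branching vertices cut what remains into segments, whose number is linear in the number of marks. Take a heavy-path decomposition~\cite{ST83} of the tree whose edges are these segments. Over the segments of each path of the decomposition, build a balanced binary tree, and make the concatenation of the segments below each node a link. Then each edge of the shortest-path tree lies on $O(\log n)$ links, and the path from the root to any marked vertex is a concatenation of $O(\log^2n)$ links.

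Let $H_T$ contain the links of all trees. Since every vertex is in at most $\kappa q$ trees, the bounds on the time, the number of links, and the links per edge follow. Moreover, for $a\in B_i$ and $b\in K_i[a]$, the set $H_T$ contains an $a$-$b$-walk of length $d(a,b)$ with $O(\log^2n)$ hops.

Put $r=\lceil8\kappa/\eta\rceil$ and $\alpha_i=\alpha+8i/r$, which is at most $\alpha+\eta\le2$ for $i\le\kappa$. We show by induction that $H\cup H_T$ is an $(\alpha_i,h_i)$-hopset up to $B_i$, where $h_0=h$ and $h_{i+1}=2r(h_i+1)+O(\log^2n)$. The case $i=0$ is the assumption, and the case $i=\kappa$ is the lemma.

For the step, take a shortest path from $x$ to $y$ of length $d>0$. Greedily partition its vertices into maximal consecutive blocks that span length at most $d/r$. The first vertices of successive blocks are more than $d/r$ apart, so there are at most $r$ blocks. Call a block served if its two ends are served with respect to $(\alpha_i,h_i)$. If all blocks are served, we join their walks by the edges between the blocks. This gives an $x$-$y$-walk of length at most $\alpha_id$ with at most $r(h_i+1)$ hops.

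Otherwise, let $x'$ be the first vertex of the first unserved block and $y'$ the last vertex of the last one. By induction, there are $a,b\in B_i$ that are reached from $x'$ and $y'$, respectively, with at most $h_i$ hops and length at most $2d/r$. Prepending the walks of the served blocks gives an $x$-$a$-walk of length at most $\alpha_id(x,x')+2d/r$ and a $y$-$b$-walk of length at most $\alpha_id(y',y)+2d/r$. Each has at most $r(h_i+1)$ hops. Also, $d(a,b)\le d(x',y')+4d/r$. The lengths of the two walks and $d(a,b)$ therefore add up to at most
\[
\alpha_id(x,x')+d(x',y')+\alpha_id(y',y)+8d/r\le\alpha_{i+1}d .
\]
If $b\in K_i[a]$ or $a\in K_i[b]$, we connect the two walks through $H_T$, and $x,y$ are served with respect to $(\alpha_{i+1},h_{i+1})$. If not, both lists are full. Then $K_i[a]$ contains a vertex of $B_{i+1}$, whose distance from $a$ is at most $d(a,b)$. Extending the $x$-$a$-walk to that vertex through $H_T$ gives length at most $\alpha_{i+1}d$ and at most $h_{i+1}$ hops. The same holds for $y$.
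\end{proof}

The next lemma allows us to postpone repairs.

\begin{lemma}
\label{lem:few}
If $H$ is an $(\alpha,h)$-hopset up to $T$ and $\alpha\le2$, then it is an $(\alpha,h')$-hopset for some $h'=O((h+1)(|T|+1)\log n)$.
\end{lemma}

\begin{proof}
Take a shortest $x$-$y$-path and place each of its vertices $v$ at position $d(x,v)$. The positions are distinct integers in $[0,2^J)$ for some $J=O(\log n)$. Call a dyadic subinterval $[i\lambda,(i+1)\lambda)$, where $\lambda$ is a power of two, \emph{bad} if it contains vertices and the first and last of them are not served. No interval of length $1$ is bad.

The first vertex of a bad interval of length $\lambda$ is within distance $2\lambda$ of a vertex of $T$. Since the path is shortest, vertices that are this close to the same vertex of $T$ have positions at most $4\lambda$ apart. So there are at most $5|T|$ bad intervals of each length. Start with $[0,2^J)$ and halve bad intervals until none is left. This gives a partition into at most $1+5|T|J$ intervals that are not bad. Join the walks serving the nonempty ones by the path edges between them.
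\end{proof}

\runin{Update algorithm.}
We now prove Theorem~\ref{thm:hopset}. Let $\sigma=\lceil n^{2\rho}\rceil$. The links are organized in levels $0,\dots,\kappa-1$, and level $j$ has period $\pi_j=\sigma^{\kappa-j}$. Initially, level $0$ is the set $H_V$ of Lemma~\ref{lem:repair} and the other levels are empty. We count this as a rebuild of level $0$ at time $0$. Each edge has a list of the links that contain it. Algorithm~\ref{alg:update} processes the updates.

\begin{algorithm}[t]
apply the update to $G$ and remove the links that it destroys\;
\If{$\sigma$ divides $\tau$}{
$j\gets$ the smallest index such that $\pi_j$ divides $\tau$\;
\eIf{$j=0$}{$T\gets V$\;}{
$T\gets$ the endpoints of all edges updated and all links destroyed since the last rebuild of a level smaller than $j$\;}
discard the links of levels $j,\dots,\kappa-1$\;
rebuild level $j$ as the set $H_T$ of Lemma~\ref{lem:repair} for the current graph\;
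}
\caption{Processing the $\tau$-th update. Discarded links do not count as destroyed.}
\label{alg:update}
\end{algorithm}

\runin{Stretch and hops.}
Let $\eta=\eps/\kappa$. We claim that right after a rebuild of level $j$, the links form a $(1+(j+1)\eta,\,O(\log^2n))$-hopset. For $j=0$, this is Lemma~\ref{lem:repair} with $H=\emptyset$. For $j>0$, consider the last rebuild of a smaller level. At that time, all links were in levels smaller than $j$ and, by induction, formed a $(1+j\eta,O(\log^2n))$-hopset. These levels have since changed only by the destruction of links. Lemmas~\ref{lem:damage} and~\ref{lem:repair} give the claim. The hop bound grows by a constant factor per level, and the number of levels is constant.

At any time, fewer than $\sigma$ updates have occurred since the last rebuild. Each destroyed $\Otilde(n^\rho)$ links. By Lemma~\ref{lem:damage}, the current links form a $(1+\eps,O(\log^2n))$-hopset up to a set of $\Otilde(n^{3\rho})$ vertices. Lemma~\ref{lem:few} yields the hop bound of the theorem.

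\runin{Size and update time.}
Each level has $\Otilde(n^{1+\rho})$ links. A rebuild of level $j>0$ looks back over at most $\pi_{j-1}=\sigma\pi_j$ updates. Hence $T$ has size $\Otilde(\sigma\pi_jn^\rho)$, can be collected in that time, and leads to $\Otilde(\pi_jn^{4\rho})$ new links. The last bound also holds for level $0$ because $\pi_0\ge n$. Level $j$ is rebuilt at most $\tau/\pi_j$ times during the first $\tau$ updates, so $\Otilde(\tau n^{4\rho})$ links are created. Each is removed at most once. The initial links are destroyed at a rate of $\Otilde(n^\rho)$ per update and are discarded only after $\pi_0$ updates. Finally, there is one rebuild per $\sigma$ updates, taking time $\Otilde(mn^\rho)$. This proves Theorem~\ref{thm:hopset}.

\section{Near-Exact Dynamic Distance Oracles}
\label{sec:oracle}

We now combine the two tools. We first maintain reachability in graphs of small depth and then derive Theorems~\ref{thm:main} and~\ref{thm:short}.

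\begin{lemma}
\label{lem:count}
Let $g$ be a sufficiently large integer constant. Consider a directed graph on $N$ nodes with fixed heights in $\{0,\dots,L\}$, where $1\le L\le N$. Suppose it has at most $M$ arcs at all times, each leading to a greater height. Put $\Psi=MN^{-1/g^8}+N^{1+11/g}$. A deterministic data structure supports arc insertions and deletions in amortized time $\Otilde(L^2\Psi)$ and reachability queries in time $\Otilde(L^2N^{1+6/g})$. It takes space $\Otilde(LN^2)$ and preprocessing time $\Otilde(L^2N\Psi)$.
\end{lemma}

\begin{proof}
For an adjacency matrix $A$, the matrix $\Pi=\sum_{i=0}^LA^i=(I-A)^{-1}$ counts paths. Its entries have $O(L\log N)$ bits. Let $D=\lceil N^{3/g}\rceil$. To compute any $D$ columns of $\Pi$, start with the matrix $X=X_0$ of the corresponding unit vectors and iterate $X\gets X_0+AX$ for $L$ rounds. In each round, apply Theorem~\ref{thm:product} to every bit position of $X$ separately. This takes time $\Otilde(L^2D\Psi)$ in total. Rows are obtained from $A^\top$ in the same way.

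For two adjacency matrices $A,A'$ with path counts $\Pi,\Pi'$, we have $\Pi'-\Pi=\Pi'(A'-A)\Pi$, that is,
\begin{equation}
\label{eq:resolvent}
\Pi'[x,y]=\Pi[x,y]+\sum_{u,v}(A'-A)[u,v]\cdot\Pi'[x,u]\cdot\Pi[v,y].
\end{equation}
We make a \emph{checkpoint} after every $D$ updates. Initially, and at every $\lceil N/D\rceil$-th checkpoint, we compute the whole matrix of path counts and drop all older data. At any other checkpoint, let $A$ belong to the previous checkpoint and $A'$ to the new one. They differ in at most $D$ entries $(u,v)$. For each of them, we compute and store column $u$ of $\Pi'$ and row $v$ of $\Pi$. This gives the claimed preprocessing time, update time, and space.

Summing~\eqref{eq:resolvent} over the checkpoints expresses each path count at the latest checkpoint as a stored entry plus $O(N)$ signed products of stored numbers. It can thus be evaluated in time $\Otilde(L^2N)$.

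For a query $(x,y)$, let $A$ belong to the latest checkpoint and $A'$ to the current graph. A summand in~\eqref{eq:resolvent} vanishes unless $u$ is lower than $y$. We can therefore use~\eqref{eq:resolvent} to compute $\Pi'[x,u]$ for the at most $D$ tails $u$ of changed arcs in order of increasing height, and then $\Pi'[x,y]$. This needs $O(D^2)$ entries of $\Pi$. The node $y$ is reachable from $x$ if and only if $\Pi'[x,y]>0$.
\end{proof}

\mainthm*

\runin{Preprocessing and space.}
Choose an integer $g=O(1/\gamma)$ with $g\ge12/\gamma$ that is large enough for Lemma~\ref{lem:count}, and let $\rho=1/(40g^8)$. We maintain a $(1+\eps/4,h)$-hopset $H$ by Theorem~\ref{thm:hopset}, where $h=\Otilde(n^{3\rho})$. Put $L=\lceil8h/\eps\rceil+h$.

For every power of two $R$ with $1\le R\le4nW$, let $u_R=\eps R/(8h)$ and define a directed graph $G_R$. Its nodes are the pairs $(v,i)\in V\times\{0,\dots,L\}$, and $i$ is the height. Each edge or link $\{x,y\}$ of weight $c$ contributes the arcs
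\[
(x,i)\to(y,\,i+\lceil c/u_R\rceil)\quad\text{and}\quad(y,i)\to(x,\,i+\lceil c/u_R\rceil)
\]
for all $i$ for which the head exists. A counter records how many edges and links contribute each arc. We maintain each of the $O(\log n)$ graphs $G_R$ by Lemma~\ref{lem:count}, with
\[
L=\Otilde(n^{3\rho}),\qquad N=n(L+1),\qquad M=\Otilde(mn^\rho L).
\]
Since $N\ge n$ and $1/g^8=40\rho$, the amortized time for one arc update is
\begin{equation}
\label{eq:arc}
\Otilde(L^2\Psi)=\Otilde\big(mn^{-30\rho}+n^{1+11/g+12\rho}\big).
\end{equation}
Set $\delta=\rho/3$. The space is $\Otilde(LN^2)=O(n^{2+\gamma})$. The preprocessing takes $N$ times the bound in~\eqref{eq:arc}, plus $\Otilde(mn^\rho)$ for the hopset. This is $O(nm^{1-\delta}+n^{2+\gamma})$.

\runin{Update algorithm.}
We update $H$ and pass all changes of $G\cup H$ on to the graphs $G_R$. On average, an update of $G$ causes $\Otilde(n^{4\rho}L)=\Otilde(n^{7\rho})$ arc updates. With~\eqref{eq:arc} and the time for the hopset, the amortized update time is
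\[
\Otilde\big(mn^{-23\rho}+n^{1+11/g+19\rho}+mn^{-\rho}\big)=O(m^{1-\delta}+n^{1+\gamma}),
\]
where we used $n\ge\sqrt m$ and $19\rho<1/g$.

\runin{Query algorithm.}
For a query $(s,t)$, the oracle returns
\[
\widehat d(s,t)=\min\big\{\,i\cdot u_R\ \big|\ (t,i)\text{ is reachable from }(s,0)\text{ in }G_R\,\big\},
\]
where the minimum ranges over all $R$ and $i$ and is $+\infty$ if the set is empty. The $\Otilde(L)$ reachability queries take time $\Otilde(L^3N^{1+6/g})=O(n^{1+\gamma})$.

\runin{Stretch.}
The following lemma completes the proof of Theorem~\ref{thm:main}.

\begin{lemma}
For all $s,t\in V$, we have $d(s,t)\le\widehat d(s,t)\le(1+\eps)\,d(s,t)$.
\end{lemma}

\begin{proof}
A path from $(s,0)$ to $(t,i)$ in $G_R$ corresponds to an $s$-$t$-walk in $G\cup H$ of length at most $i\,u_R$, as weights are rounded up. This gives the first inequality. The second is clear if $d(s,t)$ is $0$ or $+\infty$. Otherwise, $G\cup H$ has an $s$-$t$-walk with at most $h$ hops and length $\lambda\le(1+\eps/4)\,d(s,t)\le2nW$. Let $R$ be the power of two with $\lambda\le R<2\lambda$. The rounded weights of the walk sum to some $i\le\lambda/u_R+h\le L$, so the walk is present in $G_R$. Therefore,
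\[
\widehat d(s,t)\le\lambda+h\,u_R=\lambda+\eps R/8\le(1+\eps/4)^2\,d(s,t)\le(1+\eps)\,d(s,t).\qedhere
\]
\end{proof}

\runin{Short distances at all densities.}
Lemma~\ref{lem:count} gives a saving only if there are far more arcs than nodes. For bounded distances, we can enforce this by eliminating the vertices of low degree.

\shortthm*

\begin{proof}
We define exponents $\eta_{h+2}>\dots>\eta_0>0$, starting with $\eta_{h+2}=1/2$. Given $\eta_{j+1}$, choose $g_j\ge22/\eta_{j+1}$ large enough for Lemma~\ref{lem:count} and put $\eta_j=1/(8hg_j^8)$. Let $\Delta_j=m^{\eta_j}$. We may assume that $m$ is large, so that $\Delta_{j+1}\ge8\Delta_j$. Degrees count both incoming and outgoing edges.

We run one instance for each $j=0,\dots,h+1$. In instance $j$, each vertex is \emph{light}, \emph{heavy}, or \emph{off}. Vertices of degree at most $\Delta_j$ must be light, and light vertices must have degree at most $2\Delta_j$. Vertices of degree above $\Delta_{j+1}$ must be heavy, and heavy vertices must have degree at least $\Delta_{j+1}/2$. The status of a vertex changes only when these rules force it. Let $G_j$ be the subgraph induced by the vertices that are not off. Between two changes from or to the light status, a vertex sees $\Omega(\Delta_j)$ incident updates, and each such change affects $O(\Delta_j)$ edges of $G_j$. The same holds for the heavy status with $\Delta_{j+1}$. The first change of either kind is charged to the initial degree and the incident updates. So $\tau$ updates cause $O(m+\tau)$ edge changes in $G_j$.

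There are at most $4m/\Delta_{j+1}$ heavy vertices. We reserve that many slots and assign a free one to a vertex when it becomes heavy. The auxiliary graph has nodes $(x,i)$ for all slots $x$ and heights $0\le i\le h$. It has an arc from $(x,i)$ to $(y,i+r)$ if $G_j$ has a walk from $x$ to $y$ with $r\ge1$ edges whose inner vertices are all light. Any edge lies on $O(\Delta_j^h)$ such walks with at most $h$ edges, and they can be listed in that time by extending the edge in both directions through light vertices. We keep a count of the walks for each arc. The auxiliary graph thus has $N=\Theta(m^{1-\eta_{j+1}})$ nodes and $O(m\Delta_j^h)$ arcs, and an edge change in $G_j$ causes $O(\Delta_j^h)$ arc updates. We maintain it by Lemma~\ref{lem:count} with $g=g_j$.

For a query $(s,t)$, we use all instances in which neither $s$ nor $t$ is off. We list the $O(\Delta_j^h)$ walks in $G_j$ with at most $h$ edges that start at $s$ and do not continue beyond a heavy vertex, and symmetrically the walks that end at $t$. This finds all $s$-$t$-paths of length at most $h$ that have only light vertices. For every listed walk from $s$ to a heavy vertex $x$, every listed walk from a heavy vertex $y$ to $t$, and every $i\le h$, we also ask whether $(y,i)$ is reachable from $(x,0)$. Together, this determines the distance from $s$ to $t$ in $G_j$ if it is at most $h$.

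We return the minimum over all instances, which is never smaller than $d(s,t)$. If $d(s,t)\le h$, a shortest path has at most $h+1$ vertices. So one of the $h+2$ intervals $(\Delta_j,\Delta_{j+1}]$ contains none of their degrees. The path lies in that $G_j$, and the answer is exact.

In instance $j$, both an edge change (amortized) and a query take time
\[
\Otilde\Big(\Delta_j^{2h}\big(mN^{-1/g_j^8}+N^{1+11/g_j}\big)\Big)
=\Otilde\Big(m^{1/(4g_j^8)}\big(m^{1-1/(2g_j^8)}+m^{1-\eta_{j+1}/2}\big)\Big)
=\Otilde\big(m^{1-1/(4g_j^8)}\big).
\]
The initialization and the $O(m)$ additional edge changes cost $O(m)$ times as much. The theorem follows with $\delta=\min_j1/(5g_j^8)$.
\end{proof}

\section{Open Problems}
\label{sec:open}

Our oracles beat recomputation for all distances when $m\ge n^{1+\gamma}$, and for bounded distances at every density. Several questions remain.

\begin{itemize}
\item Do graphs with $O(n)$ edges have a fully dynamic oracle with stretch $1+\eps$ and time $O(n^{1-\delta(\eps)})$ per operation? Clustering around pivots as in~\cite{BCCCFS23} reduces the number of nodes by a factor $K$, but it can multiply the number of arcs by $K^{\Theta(1/\eps)}$. That is more than Theorem~\ref{thm:product} saves.
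\item Can Theorem~\ref{thm:main} be achieved in truly subquadratic space when $m\le n^{2-\Omega(1)}$? Can the oracle report paths, or have worst-case update time?
\item Does Corollary~\ref{cor:main} extend to weighted directed graphs? Only the hopset uses that the graph is undirected.
\item How large can the saving in Theorem~\ref{thm:product} be? With a shared part of size $N^{1+\gamma}$, we save a factor $N^{\Omega(\gamma^8)}$. Is $N^{\Omega(\gamma)}$ possible?
\end{itemize}

\end{document}
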